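# Optimal Average Time for Shellsort, and Tight Lower Bounds for Shellsort Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $n$ there is a decreasing sequence of $O(\log n)$ increments with which Shellsort sorts $n$ keys in $O(n\log n)$ time on average. Moreover, if the increments are drawn at random, the expected time is $O(n\log n)$ on every input. This is optimal and answers a long-standing question; the previous bound was $O(n\log^2 n)$. We also determine the worst-case tradeoff between time and number of passes. For every fixed $m$, the best $m$-pass Shellsort takes time $\Theta(n^{1+\varepsilon_m})$, for an explicit rational number $\varepsilon_m=1/\sqrt m+O(1/m)$.

Our lower bound argument also settles the size of Shellsort networks. In 1971 Pratt built one with $O(n\log^2 n)$ comparators. In FOCS'92 Plaxton, Poonen and Suel proved this optimal up to a factor of $O((\log\log n)^2)$. We remove that factor.

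## 1 Introduction

### 1.1 Background and Main Results

Shellsort [She59] is one of the oldest sorting algorithms, and its analysis has been studied for over sixty years [Pra71, Yao80, IS85, Sed86, Cyp93, Poo93, PS97, JK97, JLV00]. It is specified by a sequence of *increments* $h_1,\dots,h_m$. Its $t$-th *pass* applies insertion sort to each residue class of positions modulo $h_t$.

The best-known question about Shellsort is whether some choice of increments gives average time $O(n\log n)$; see [Knu98, Sed96, JLV00]. Jiang, Li and Vitányi [JLV00] showed that this would require $\Theta(\log n)$ passes. To our knowledge, the best upper bound on the average time has been Pratt's worst-case bound of $O(n\log^2 n)$ [Pra71].

A second question concerns the least worst-case time $T(n,m)$ attainable with at most $m$ passes. Unless $m$ is close to $\log^2 n$ or larger, it is known that $T(n,m)=n^{1+\Theta(1/\sqrt m)}$ [IS85, Poo93, PS97]. The constants in the exponents of the upper and lower bounds do not match.

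In this paper we answer both questions.

1. For every $n$ there is a distribution over strictly decreasing sequences of $O(\log n)$ increments under which Shellsort takes expected time $O(n\log n)$ on every input. Consequently, some fixed sequence has average time $O(n\log n)$ (Theorem 6.4).
2. There are rational numbers $\varepsilon_m=1/\sqrt m+O(1/m)$ such that $T(n,m)\ge n^{1+\varepsilon_m}/3200$ for all $n\ge3$ and all $m$ (Theorem 4.6).
3. This bound is tight up to a constant factor for every fixed $m$, and up to a polylogarithmic factor for all $m\le\log^2 n$ (Theorems 6.6 and 6.7).

The first few exponents are as follows.

| $m$ | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|
| $1+\varepsilon_m$ | $2$ | $5/3$ | $11/7$ | $35/23$ | $28/19$ |

The sequence in the first result depends on $n$. The constants in that result are large, and we have not tried to reduce them.

### 1.2 Lower Bounds for Shellsort Networks

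In a *Shellsort network* each pass is carried out by a fixed list of comparators between positions at distance $h_t$. Pratt [Pra71] used the increments $2^p3^q$ to obtain a network of size $O(n\log^2 n)$ and depth $O(\log^2 n)$. Cypher [Cyp93] proved that size $\Omega(n\log^2 n/\log\log n)$ is necessary when the increments decrease. For arbitrary increments, Plaxton, Poonen and Suel [PPS92, Poo93, PS97] proved a bound of $\Omega(n\log^2 n/(\log\log n)^2)$.

We prove that every Shellsort network has size $\Omega(n\log^2 n)$ and depth $\Omega(\log^2 n)$, whatever the order of its increments (Theorem 5.2). Thus Pratt's network is optimal up to constant factors.

One gap remains. For Shellsort itself, with no limit on the number of passes, we do not decide where the optimal worst-case time lies between $n\log^2 n/(\log\log n)^2$ and $n\log^2 n$. We do show that the worst-case costs of the individual passes always add up to $\Omega(n\log^2 n)$ (Theorem 4.5). Hence no analysis that treats the passes separately can improve on Pratt's bound.

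### 1.3 Overview and Our Techniques

Our approach has parallels in the work of Dinitz, Elkin and Solomon [DES08] on the tradeoff between the depth and the weight of spanning trees.

For upper bounds, they connect the points of a line using few hops and small *load*. The triangle inequality then turns small load into small weight in an arbitrary metric. A similar principle holds for the disorder of an array. The disorder at distance $d$, suitably weighted, satisfies the triangle inequality in $d$. We route every long distance in four hops, each a multiple of a candidate increment, with constant load. It follows that a random pass removes a constant fraction of the weight, unless the weight is already small for the current increment.

For lower bounds, they encode points by distinct words and count the available words. They also use the fact that weight is the sum of the *coverings* of the points of the line. Their bounds removed a $\log\log n$ factor from the spanner bound of Agarwal, Wang and Yin [AWY05]. In our setting the line is the axis of length scales. A pass covers a scale $A$ if it is the first to disturb some wave-shaped input of amplitude about $A$. A cheap pass can cover only a short interval of scales, while counting words shows that every scale is heavily covered. Summing over all scales, instead of examining a single one, gives the tight bound for networks.

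### 1.4 Related Work

Earlier upper bounds for the worst case rest on the Frobenius problem [Pra71, IS85, Sed86], and so do ours. The increments $a^p(a+1)^q$, due to Chazelle (see [IS85]), give an exponent of about $1+\sqrt{2/m}$. We gain by using generic increments. That generic tuples have small Frobenius numbers is known in other forms [AH09, Mar10]; we prove the versions that we need.

Earlier lower bounds [Pra71, Cyp93, Poo93, PS97] use inputs that the first passes leave unchanged. We do the same, with inputs obtained from Dirichlet's pigeonhole argument.

Average-case analyses are available for two and three passes [Knu98, Yao80, JK97]. Goodrich's randomized Shellsort [Goo11] runs in $O(n\log n)$ time, but it is a different algorithm: it replaces the passes by comparisons along random matchings. Bounding a global quantity through routes of small load is also familiar from the canonical path method for Markov chains.

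### 1.5 The Structure of the Paper

Section 2 fixes the notation. Section 3 defines the weight of an array and computes how it decreases. Section 4 proves the lower bounds, and Section 5 applies them to networks. Section 6 contains the upper bounds, first for the average time and then for the worst case. Appendix A collects the properties of $\varepsilon_m$.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and $z_+=\max\{z,0\}$. We denote by $\|z\|$ the distance from $z$ to the nearest integer. Throughout, $n\ge3$.

An *array* is a permutation $\sigma$ of $[n]$, where $\sigma(y)$ is the key at position $y$. A pair of positions $y<y'$ is *inverted* if $\sigma(y)>\sigma(y')$. An *$h$-chain* is a residue class of positions modulo $h$. Let $\mathrm{inv}_h(\sigma)$ be the number of inverted pairs that lie within $h$-chains. The array is *$h$-sorted* if this number is zero.

A pass with increment $h$ exchanges the two keys of each such pair exactly once, at a moment when they are neighbors in their chain. It makes no other exchanges. Its *cost* is $n-h+\mathrm{inv}_h(\sigma)$, which is within a factor of 2 of its number of comparisons. Time means total cost.

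Increments belong to $[n-1]$ and are listed in the order of use. One of them must equal 1, since otherwise the input $2,1,3,\dots,n$ is never changed.

A *Shellsort network* consists of one stage per increment. Stage $t$ uses only comparators $(y,y+h_t)$, which put the smaller key at $y$. Its output must be $h_t$-sorted for every input of the network. Let $\mathrm{Net}(n,m)$ be the least number of comparators in such a network with at most $m$ stages.

**Fact 2.1** ([GK72]; [Knu98, §5.2.1]). *An $h$-sorted array remains $h$-sorted after a pass with any increment.*

Let $S_t$ be the set of nonnegative integer combinations of $h_1,\dots,h_t$.

**Corollary 2.2.** *Suppose that $S_{t-1}$ contains every integer in $[F,n)$. Then pass $t$ makes at most $nF/h_t$ exchanges, and it can be carried out by $nF/h_t$ comparators.*

**Proof.** By Fact 2.1 and transitivity, no pair at distance at least $F$ is inverted before the pass. So the insertion of any key moves it by at most $F/h_t$ steps along its chain. ∎

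Finally, we define the exponents. For $\varepsilon>0$, an *$(m,\varepsilon)$-schedule* is a sequence of reals $\ell_1\ge\dots\ge\ell_m=0$ with the following property. Put $e_t=\ell_t+\varepsilon$, and call $t$ *constrained* if $e_t<1$. Then

$$\sum_{i<t}(e_t-\ell_i)_+\ \ge\ e_t\qquad\text{for every constrained } t. \tag{1}$$

Let $\varepsilon_m$ be the infimum of the values $\varepsilon$ for which an $(m,\varepsilon)$-schedule exists. Appending a zero to a schedule gives a schedule, so $\varepsilon_m$ is non-increasing in $m$.

## 3 Monotonicity of the Weight

In this section we attach a weight to every array, and determine how much of it a pass removes. For $d\ge1$ define

$$\omega_\sigma(d)=\sum_{1\le y\le n-d}\big(\sigma(y)-\sigma(y+d)\big)_+,\qquad W(\sigma)=\sum_{d\ge1}\omega_\sigma(d).$$

Thus $W(\sigma)$ is the total length of the graph of inverted pairs, when each key $v$ is placed at the point $v$ of the line. Let $\delta(y)=\sigma(y)-y$. The first assertion below is a classical identity [DS51].

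**Lemma 3.1.** *We have $W(\sigma)=\frac12\sum_y\delta(y)^2$. A pass with increment $h$ decreases $W$ by exactly $h\sum_{i\ge1}\omega_\sigma(ih)$.*

**Proof.** The quantity $\frac12\sum_y\delta(y)^2$ equals a constant minus $\sum_y y\,\sigma(y)$. Exchanging keys $a>b$ at positions $y$ and $y+h$ therefore decreases it by $h(a-b)$. Summing over the exchanges of the pass gives a decrease of $h\sum_i\omega_\sigma(ih)$. For $h=1$ the decrease is $W(\sigma)$ and the final value is zero. This proves the identity, and with it the second assertion. ∎

**Lemma 3.2.** *For all $d,d',h\ge1$:*

1. $\omega_\sigma(d+d')\le\omega_\sigma(d)+\omega_\sigma(d')$.
2. $\omega_\sigma(d)\le\sqrt{2nW(\sigma)}$.
3. $\mathrm{inv}_h(\sigma)\le\frac2h\sqrt{2nW(\sigma)}$.

**Proof.** For the first assertion, apply $(a-c)_+\le(a-b)_++(b-c)_+$ to the keys at positions $y$, $y+d$ and $y+d+d'$, and sum over $y$.

By Lemma 3.1 and Cauchy–Schwarz, $\sum_y|\delta(y)|\le\sqrt{2nW(\sigma)}$. The second assertion follows, since $(\sigma(y)-\sigma(y+d))_+\le\delta(y)_++(-\delta(y+d))_+$.

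If $(y,y+ih)$ is inverted, then $\delta(y)>ih/2$ or $\delta(y+ih)<-ih/2$. Charge the pair to an endpoint for which this holds. A position $z$ is charged at most $2|\delta(z)|/h$ times, which gives the third assertion. ∎

## 4 Lower Bounds

In this section we fix an arbitrary sequence of increments. We first relate the cost of a pass to the scales that it covers (Section 4.1), and then show that every scale is heavily covered (Section 4.2). Sections 4.3 and 4.4 derive the bounds for long and short sequences, respectively.

### 4.1 Wave Inputs

A *scale* is a real number $A\in(2,n]$. A real number $\alpha$ *respects* an integer $h$ at scale $A$ if $\|\alpha h\|\le h/A$. Pass $t$ *covers* $A$ if some $\alpha$ respects $h_1,\dots,h_{t-1}$ at this scale but does not respect $h_t$. In that case $h_t<A/2$.

A pass is *active* if it covers some scale. The *reach* of an active pass is

$$R_t=\sup\{A/h_t : \text{pass } t\text{ covers } A\}>2 .$$

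Given $A$, $\alpha$ and $\theta\in[0,1)$, assign to each position $y$ the value $y+A\|\alpha y+\theta\|$. The *wave input* $\sigma_\theta$ is the array of ranks of these values. In a tie, the left position receives the smaller rank.

**Lemma 4.1.** *If $\alpha$ respects $d$, then every $\sigma_\theta$ is $d$-sorted. Otherwise, for uniformly random $\theta$, each pair $(y,y+d)$ is inverted with probability $\frac12-\frac dA>0$.*

**Proof.** Put $\beta=\|\alpha d\|$ and $\varphi=\alpha y+\theta$, so that $\varphi$ is uniform modulo 1. The pair is inverted if and only if $\|\varphi\|-\|\varphi+\alpha d\|>d/A$. The left-hand side equals $\beta$ on an arc of length $\frac12-\beta$, and equals $-\beta$ on another such arc. On each of the two remaining arcs, of length $\beta$, it varies linearly between these values. So it never exceeds $d/A$ when $\beta\le d/A$. Otherwise it does so on a set of measure $(\frac12-\beta)+(\beta-\frac dA)$. ∎

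**Lemma 4.2.** *Suppose that pass $t$ covers $A$, and let $\alpha$ witness this. Every wave input reaches pass $t$ unchanged. If $A\ge8h_t$, then one of them satisfies $\mathrm{inv}_{h_t}(\sigma_\theta)\ge nA/(200h_t)$.*

**Proof.** The first assertion follows from Lemma 4.1. For the second, write $h=h_t$ and $\beta=\|\alpha h\|>h/A$. Let $K=\lfloor A/(8h)\rfloor\ge A/(16h)$. Call $i\in[K]$ *good* if $\|i\beta\|>ih/A$, that is, if $\alpha$ does not respect $ih$.

We claim that at least $K/4$ indices are good. Let $r=\lfloor1/(2\beta)\rfloor\ge1$, so that $\frac14<r\beta\le\frac12$.

*Case 1: $r\ge K/2$.* Every $i\le\min\{r,K\}$ is good, because $\|i\beta\|=i\beta$.

*Case 2: $r<K/2$.* For every $i\in[K-r]$ we have $\|i\beta\|+\|(i+r)\beta\|\ge r\beta>\frac14$. Since $Kh/A\le\frac18$, one of $i$ and $i+r$ is good. Each index arises at most twice in this way, so at least $(K-r)/2\ge K/4$ indices are good.

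For a good $i$ we have $ih\le A/8\le n/8$. Hence there are at least $7n/8$ pairs at distance $ih$, and each is inverted with probability at least $3/8$. The expectation of $\mathrm{inv}_h(\sigma_\theta)$ is therefore at least

$$\frac K4\cdot\frac{7n}8\cdot\frac38\ \ge\ \frac{21\,nA}{4096\,h}\ \ge\ \frac{nA}{200\,h}.\qquad∎$$

Let $c_t$ denote the maximum cost of pass $t$ over all inputs of the algorithm. If pass $t$ covers a scale $A<8h_t$, then its cost is at least $n-h_t>n/2>nA/(16h_t)$. Together with Lemma 4.2, this gives

$$c_t\ \ge\ nR_t/200\qquad\text{for every active pass } t. \tag{2}$$

### 4.2 Lower Bounds for Covering

**Lemma 4.3.** *For every scale $A$,*

$$\prod_{t\text{ covers }A}\lceil A/h_t\rceil\ \ge\ \lceil A\rceil-1 .$$

*In particular, $\prod_{t\text{ covers }A}(2A/h_t)\ge A/2$.*

**Proof.** Let $M=\lceil A\rceil-1$, so that $A/2\le M<A$. For each covering pass $t$, divide the circle $\mathbb R/\mathbb Z$ into $\lceil A/h_t\rceil$ equal half-open arcs. Associate with each $k\in\{0,\dots,M-1\}$ a word with one letter per covering pass. The letter for pass $t$ names the arc that contains $kh_t/M$. It suffices to show that these $M$ words are distinct.

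Suppose that $k\ne k'$ have the same word, and let $\alpha=(k-k')/M$. Then $\alpha$ respects the increment of every covering pass. However, $\|\alpha\|\ge1/M>1/A$, so $\alpha$ does not respect the increment 1. Consider the first pass whose increment is not respected by $\alpha$. By definition this pass covers $A$, a contradiction. ∎

### 4.3 Long Sequences

We now sum the covering over all scales.

**Lemma 4.4.** *The active passes satisfy $\sum_t\ln^2(2R_t)\ge\ln^2(n/2)$. Consequently:*

1. $\sum_tR_t\ge\ln^2(n/2)/1.1$.
2. *If there are at most $m$ passes and $m\le\frac14\ln^2(n/2)$, then $\sum_tR_t\ge\frac14\,m\,n^{1/\sqrt m}$.*

**Proof.** Put $L=\ln(n/2)$. An active pass $t$ covers only scales in $(2h_t,R_th_t]$. By Lemma 4.3, every scale $A$ satisfies

$$\ln(A/2)\ \le\sum_{\text{active } t\,:\ 2h_t<A\le R_th_t}\ln(2A/h_t).$$

Integrate over $(2,n]$ with respect to $dA/A$. The left-hand side gives $L^2/2$. Pass $t$ contributes at most $\int_2^{R_t}\ln(2u)\,du/u\le\frac12\ln^2(2R_t)$. This proves the main inequality.

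The first consequence follows from $\ln^2(2R)\le(8/e^2)R\le1.1R$, which holds for $R\ge2$.

For the second, let $k\le m$ be the number of active passes. The function $z\mapsto e^{\sqrt z}$ is increasing and convex for $z\ge1$. Applying Jensen's inequality to the numbers $\ln^2(2R_t)>1$ gives $\sum_t2R_t\ge k\,e^{L/\sqrt k}$. The right-hand side is non-increasing in $k$ for $k\le L^2/4$. It is therefore at least $m\,e^{L/\sqrt m}\ge\frac12m\,n^{1/\sqrt m}$. ∎

Combining Lemma 4.4 with (2) yields the following theorem.

**Theorem 4.5.** *For every sequence of increments, $\sum_tc_t\ge n\ln^2(n/2)/220$.*

### 4.4 Short Sequences

To bound the time on a single input we use the pass of largest reach.

**Theorem 4.6.** *If there are at most $m$ passes, then some active pass has reach at least $n^{\varepsilon_m}/16$. Hence $T(n,m)\ge n^{1+\varepsilon_m}/3200$.*

**Proof.** By Lemma 4.3 an active pass exists. Let $R>2$ be the largest reach. List the increments in non-increasing order as $g_1\ge\dots\ge g_k=1$, where $k\le m$. Put $\ell_t=\log_ng_t$ and $\varepsilon=\log_n(16R)$. We show that this is a $(k,\varepsilon)$-schedule.

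Let $t$ be constrained, and let $A=2Rg_t$. Then $8A=n^{e_t}<n$ and $A>4$, so $A$ is a scale. A pass that covers $A$ has increment at least $A/R=2g_t$. This increment is therefore at least 2, and it is one of $g_1,\dots,g_{t-1}$.

Since $\lceil A/2\rceil<A-1$, Lemma 4.3 shows that at least two passes cover $A$. Applying the lemma once more, with products over the covering passes,

$$\prod\frac{8A}{g_i}\ \ge\ 16\prod\frac{2A}{g_i}\ \ge\ 8A .$$

Taking logarithms to the base $n$ gives (1). Thus $\varepsilon\ge\varepsilon_k\ge\varepsilon_m$, and the bound on $T(n,m)$ follows from (2). ∎

## 5 Shellsort Networks

A network must be prepared for the worst input of every stage. In this section we use this observation to bound its size.

**Lemma 5.1.** *If pass $t$ is active, then stage $t$ of any Shellsort network with the same increments has at least $nR_t/200$ comparators.*

**Proof.** Suppose that pass $t$ covers $A$, and write $h=h_t$. The corresponding wave inputs reach stage $t$ unchanged. Each comparator of this stage decreases $\mathrm{inv}_h$ by at most one. So if $A\ge8h$, Lemma 4.2 shows that there are at least $nA/(200h)$ comparators.

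Now let $A<8h$. By Lemma 4.1, for every $y\in[n-h]$ the pair $(y,y+h)$ is inverted in some wave input. To sort the chain of $y$ on that input, some key must cross between $y$ and $y+h$. Only the comparator $(y,y+h)$ can move it across. The stage thus has at least $n-h>nA/(16h)$ comparators. Taking the supremum over $A$ completes the proof. ∎

Lemmas 4.4 and 5.1 and Theorem 4.6 imply the next theorem. For the depth, note that a parallel step contains at most $n/2$ comparators.

**Theorem 5.2.** *Every Shellsort network on $n$ keys has size at least $n\ln^2(n/2)/220$ and depth at least $\ln^2(n/2)/110$. Moreover, $\mathrm{Net}(n,m)\ge n^{1+\varepsilon_m}/3200$ for all $m$, and $\mathrm{Net}(n,m)\ge m\,n^{1+1/\sqrt m}/800$ for $m\le\frac14\ln^2(n/2)$.*

## 6 Upper Bounds

In this section we construct increments. Section 6.1 deals with the average time and uses only Section 3. Section 6.2 matches Theorem 4.6.

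### 6.1 Upper Bounds for Long Sequences

Fix $\kappa=1000$. For an integer $x\ge2\kappa^2$, let $w(x)=\lfloor5x/\kappa\rfloor$ and define the *block*

$$Q(x)=\{x,x+1,\dots,x+w(x)\}.$$

Its size lies between $5x/\kappa$ and $6x/\kappa$.

A *hop* is a pair $(i,q)$ with $i\ge1$ and $q\in Q(x)$, and its *length* is $iq$. A *route* for $d$ is a list of hops whose lengths add up to $d$. Given a family of routes, the *load* of a hop is its total number of occurrences in them.

**Lemma 6.1.** *One can choose a route of at most four hops for each integer $d\ge\kappa x$ so that every hop has load at most $4\kappa$.*

**Proof.** Let $w=w(x)$ and $p=2x+w$. The map $q\mapsto p-q$ is a bijection of $Q(x)$. Every $d\ge\kappa x$ can be written uniquely as

$$d=\kappa x+2pj+\kappa a+b,$$

with nonnegative integers $j,a,b$ such that $b<\kappa$ and $\kappa a+b<2p$. We have $2p/\kappa\le4.01x/\kappa$ and $\kappa\le x/(2\kappa)$. Hence

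$$a+b\ \le\ 2p/\kappa+\kappa-1\ \le\ 4.51x/\kappa-1\ \le\ w .$$

So both $q=x+a$ and $q'=x+a+b$ belong to $Q(x)$. Since $(\kappa-1)q+q'=\kappa x+\kappa a+b$, we obtain

$$d=(j+\kappa-1)\,q+j\,(p-q)+(j+1)\,q'+j\,(p-q').$$

These four terms form the route for $d$; terms with coefficient zero are omitted.

Fix a hop and one of the four places in the route. They determine $j$, and either $a$ or $a+b$. The choice of $b$ then determines $d$. So the hop occurs at most $\kappa$ times in that place. ∎

The next lemma converts this bound on the load into a decrease of the weight.

**Lemma 6.2.** *Let $Q(x)\subseteq[n-1]$, and let $\sigma$ be any array. Let $\sigma'$ result from a pass whose increment is uniformly random in $Q(x)$. Then*

$$\mathbb E\,W(\sigma')\ \le\ \tfrac{47}{48}\,W(\sigma)+\tfrac1{24}\,\kappa^2nx^2 .$$

**Proof.** Write $W=W(\sigma)$ and $\Gamma=W-\mathbb E\,W(\sigma')$. By Lemma 3.1,

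$$\Gamma=\frac1{|Q(x)|}\sum_{q\in Q(x)}q\sum_{i\ge1}\omega_\sigma(iq)\ \ge\ \frac\kappa6\sum_{q\in Q(x)}\sum_{i\ge1}\omega_\sigma(iq).$$

Apply Lemma 3.2(1) along the routes of Lemma 6.1. This gives

$$\sum_{d\ge\kappa x}\omega_\sigma(d)\ \le\ 4\kappa\sum_{q\in Q(x)}\sum_{i\ge1}\omega_\sigma(iq)\ \le\ 24\,\Gamma .$$

For the short distances, Lemma 3.2(2) and the AM–GM inequality give

$$\sum_{d<\kappa x}\omega_\sigma(d)\ \le\ \kappa x\sqrt{2nW}\ \le\ \tfrac12W+\kappa^2nx^2 .$$

Adding the two bounds, we obtain $\frac12W\le24\Gamma+\kappa^2nx^2$, which is the assertion. ∎

We can now describe the increments. Let $x_1=2\kappa^2$ and $x_{i+1}=x_i+w(x_i)+1$. The blocks $Q(x_1),Q(x_2),\dots$ are consecutive disjoint intervals, and

$$1.005\,x_i\ \le\ x_{i+1}\ \le\ 1.006\,x_i .$$

Assume that $n\ge x_2$; for smaller $n$ the single increment 1 will do. Let $s=O(\log n)$ be the largest index with $x_{s+1}\le n$. Choose $q_i\in Q(x_i)$ uniformly and independently for $i\in[s]$. The sequence of increments is

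$$q_s>q_{s-1}>\dots>q_1>1 .$$

Fix any input, and let $W_i$ be the weight of the array just before the pass with increment $q_i$.

**Lemma 6.3.** *For every $i\in[s]$, $\ \mathbb E\,W_i\le5\kappa^2nx_i^2$.*

**Proof.** We use downward induction on $i$.

*Base.* Since $n<x_{s+2}\le1.013\,x_s$, we have $W_s\le n^3/2\le nx_s^2$.

*Induction step.* The array before the pass with increment $q_i$ is independent of $q_i$. Hence Lemma 6.2 gives

$$\mathbb E\,W_{i-1}\ \le\ \Big(\frac{47\cdot5}{48}+\frac1{24}\Big)\kappa^2nx_i^2\ \le\ 4.9375\cdot1.006^2\,\kappa^2nx_{i-1}^2\ \le\ 5\kappa^2nx_{i-1}^2 .\qquad∎$$

**Theorem 6.4.** *With these random increments, Shellsort takes expected time $O(n\log n)$ on every input. For every $n$ there is a fixed, strictly decreasing sequence of $O(\log n)$ increments whose average time over all $n!$ inputs is $O(n\log n)$.*

**Proof.** By Lemma 3.2(3), the pass with increment $q_i$ costs at most $n+2\sqrt{2nW_i}/x_i$. By Lemma 6.3 and the concavity of the square root, its expected cost is at most $n+2\sqrt{10}\,\kappa n\le7\kappa n$.

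The weight never increases, so the final pass costs at most $n+2\sqrt{2nW_1}$. This has expectation at most $7\kappa x_1n=O(n)$. The expected total is therefore $O(sn)=O(n\log n)$.

Now average this bound over all inputs and exchange the order of the two expectations. Some outcome of the increments has average time $O(n\log n)$. ∎

**Remark.** Every comparison sort needs $\Omega(n\log n)$ comparisons on average, so the theorem is optimal. The same proof applies to any fixed distribution on the inputs.

### 6.2 Upper Bounds for Short Sequences

In this section we turn a schedule into increments $h_t\approx n^{\ell_t}$. Put $\varepsilon=\varepsilon_m$. By Lemma A.2, there is an $(m,\varepsilon)$-schedule in which $\varepsilon$ and all the $\ell_t$ are rational and $\ell_t\le1-\varepsilon$.

If $t$ is unconstrained, then $n/h_t$ is at most about $n^\varepsilon$, and Corollary 2.2 applies with $F=n$. For constrained $t$ we shall arrange that it applies with $F\approx n^{e_t}$. For such $t$, let $I_t=\{i<t:\ell_i<e_t\}$, which is nonempty by (1).

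We begin with fixed $m$. Let $\nu$ be a common denominator of $\varepsilon$ and the $\ell_t$. Define the integers $a_t=\nu\ell_t$ and $b_t=\nu e_t$.

**Lemma 6.5.** *There are an integer $\Delta\ge1$ and polynomials $P_1,\dots,P_m$ with positive integer coefficients, $\deg P_i=a_i$ and $P_i(0)=1$, that have the following property. For every constrained $t$ and every $0\le k<b_t$,*

$$\Delta z^k=\sum_{i\in I_t}F_i(z)P_i(z)$$

*for some integer polynomials $F_i$ with $\deg F_i<b_t-a_i$.*

**Proof.** Regard the coefficients of the $P_i$, of degree at most $a_i$, as unknowns. For constrained $t$, consider the linear map $(F_i)\mapsto\sum_{i\in I_t}F_iP_i$ into the rational polynomials of degree less than $b_t$.

Suppose that $P_i=z^{u_i}$ with $0\le u_i\le a_i$. Then the image is spanned by the monomials whose exponents lie in the intervals $[u_i,u_i+b_t-a_i)$. Each interval can be placed anywhere inside $[0,b_t)$, and by (1) their total length is at least $b_t$. So the map is onto for suitable $u_i$. Hence one of its $b_t\times b_t$ minors is a nonzero polynomial in the unknowns.

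Choose positive rational coefficients at which these minors, one for each constrained $t$, are all nonzero. Divide each $P_i$ by $P_i(0)$. Then substitute $Dz$ for $z$, where the positive integer $D$ clears all denominators. Both operations preserve surjectivity. Finally, choose preimages of the monomials, and let $\Delta$ be a common denominator of their coefficients. ∎

**Theorem 6.6.** *For every fixed $m$, both $T(n,m)$ and $\mathrm{Net}(n,m)$ are $\Theta(n^{1+\varepsilon_m})$.*

**Proof.** The lower bounds are Theorems 4.6 and 5.2. For the upper bound, let $n$ be large; implied constants may depend on $m$. Let $q$ be the least multiple of $\Delta$ with $q\ge n^{1/\nu}$, and put $h_i=P_i(q)$. Then $h_i=\Theta(n^{\ell_i})$, $\ h_i\equiv1\pmod\Delta$, and $h_m=1$.

Let $t$ be constrained, and fix $j\in I_t$. For large $n$ we have $h_j\le q^{b_t}$. Expand an integer $u\in[0,h_j)$ in base $q$, and apply Lemma 6.5 to each power of $q$. This yields

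$$\Delta u=\sum_{i\in I_t}\gamma_ih_i,\qquad|\gamma_i|\le B_i,$$

with integers $\gamma_i$, where the integers $B_i=O(q^{b_t-a_i})$ do not depend on $u$.

It follows that all the numbers $\sum_{i\in I_t}B_ih_i+\Delta u$ belong to $S_{t-1}$. They are $O(q^{b_t})$, and they represent every residue modulo $h_j$, because $\gcd(\Delta,h_j)=1$. Adding multiples of $h_j$, we see that $S_{t-1}$ contains every integer from $O(n^{e_t})$ on.

By Corollary 2.2, every pass has cost $O(n^{1+\varepsilon})$, and can be carried out by that many comparators. ∎

When $m$ grows with $n$ we use random primes instead.

**Theorem 6.7.** *For $m\le\log^2n$, both $T(n,m)$ and $\mathrm{Net}(n,m)$ are $O(m^4\log^3n\cdot n^{1+\varepsilon_m})$.*

**Proof.** Let $n$ be large. Cut the schedule at its first zero, so that $\ell_t>0$ for $t<m$. Let $\Lambda=4C m\ln n$, where the absolute constant $C\ge1$ is chosen below. For $t<m$, put $H_t=\Lambda n^{\ell_t}$ and let $h_t$ be an independent uniformly random prime in $(H_t,2H_t]$. Let $h_m=1$. Increments that are at least $n$ play no part in representing smaller integers, and we drop them at the end.

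Fix a constrained $t$, and put $Y=\Lambda^2n^{e_t}$. By (1), the set $I_t$ has at least two elements, one of which is $t-1$, and

$$\prod_{i\in I_t}Y/H_i\ \ge\ \Lambda^{|I_t|}n^{e_t}\ \ge\ Y .$$

Condition on $M=h_{t-1}$, and let $I=I_t\setminus\{t-1\}$. Then $\prod_{i\in I}Y/H_i\ge H_{t-1}\ge M/2$. Consider the integer words $(\gamma_i)_{i\in I}$ with $0\le\gamma_i<\min\{M,Y/H_i\}$. There are at least $M/2$ of them. The *value* of a word is $\sum_i\gamma_ih_i$. It belongs to $S_{t-1}$ and is at most $2mY$.

Take two distinct words, and an index $i$ at which they differ. Given the other increments, their values agree modulo $M$ only if $h_i$ lies in one particular residue class. The interval $(H_i,2H_i]$ contains at most $H_i/M+1\le3H_i/M$ integers of that class. By Chebyshev's estimate it contains $\Omega(H_i/\ln n)$ primes. So the values agree with probability $O(\ln n/M)$.

For given increments, let $\rho_t$ be the probability that two independent uniformly random words have the same value modulo $M$. We have shown that $\mathbb E[M\rho_t]\le C\ln n$ for a suitable absolute constant $C$. By Markov's inequality and a union bound, we can fix the increments so that $M\rho_t\le\Lambda/2$ for all constrained $t$.

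The set $X$ of residues of the values then satisfies $|X|\ge1/\rho_t\ge2M/\Lambda$. Since $M>\Lambda$, we get $|X|-1\ge M/\Lambda$. The Cauchy–Davenport theorem implies that the $k$-fold sumset of $X$ modulo the prime $M$ has at least $\min\{M,k(|X|-1)+1\}$ elements. Hence sums of $\lceil\Lambda\rceil$ values represent every residue. Adding multiples of $M$, we see that $S_{t-1}$ contains every integer from $4m\Lambda Y$ on.

By Corollary 2.2, each pass $t<m$ needs $O(m\Lambda^2n^{1+\varepsilon})$ exchanges or comparators, and the last pass needs $O(m\Lambda^3n^{1+\varepsilon})$. The total is $O(m\Lambda^3n^{1+\varepsilon})$. ∎

Theorems 4.6 and 6.7 and Lemma A.1 imply the following.

**Corollary 6.8.** *If $m\to\infty$ and $m=o\big((\log n/\log\log n)^2\big)$, then $T(n,m)=n^{1+(1+o(1))/\sqrt m}$.*

## Appendix A: Properties of the Exponents

In this appendix we estimate $\varepsilon_m$, show that it is rational, and compute its first values.

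**Lemma A.1.** *We have $\varepsilon_m\ge1/\sqrt m$ for all $m$, and $\varepsilon_m\le1/(\sqrt{m+3}-2)$ for $m\ge2$.*

**Proof.** We claim that every $(m,\varepsilon)$-schedule satisfies

$$\sum_{i\,:\ \ell_i<z\le\ell_i+\varepsilon}(z-\ell_i)\ \ge\ z\qquad\text{for all } z\in(0,1).$$

If $z\le\varepsilon$, the term $i=m$ suffices. Otherwise let $t$ be the first index with $e_t<z$. By (1), the function $u\mapsto\sum_{i<t}(u-\ell_i)_+-u$ is nonnegative at $e_t$. At least one summand is positive there, so the function is non-decreasing from that point on. Since $z\le e_i$ for all $i<t$, the claim follows. Integrating it over $(0,1)$ gives $m\varepsilon^2/2\ge1/2$.

For the upper bound, let $\varepsilon=1/(\sqrt{m+3}-2)$, and take the entries $\varepsilon(\sqrt j-2)$ for $j=m+3,m+2,\dots,4$. If the entry for $j$ is constrained, then $(\sqrt j+1)^2<m+3$. The left-hand side of (1), divided by $\varepsilon$, is then

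$$\sum_{i>j}\big(\sqrt j+1-\sqrt i\big)_+\ \ge\ \int_j^{(\sqrt j+1)^2}\big(\sqrt j+1-\sqrt u\big)\,du-1\ =\ \sqrt j-\tfrac23 .$$

This exceeds the required value $\sqrt j-1$. ∎

**Lemma A.2.** *The number $\varepsilon_m$ is rational, and there is an $(m,\varepsilon_m)$-schedule with rational entries in $[0,1-\varepsilon_m]$.*

**Proof.** The all-zero sequence shows that $\varepsilon_m\le1$. For $\varepsilon\le1$, replacing each $\ell_t$ by $\min\{\ell_t,1-\varepsilon\}$ preserves the conditions of a schedule. By Lemma A.1 we may thus assume that $1/m\le\varepsilon\le1$ and $0\le\ell_t\le1-\varepsilon$.

The condition for $t$ says that $e_t\ge1$, or that $\sum_{i\in I}(e_t-\ell_i)\ge e_t$ for some $I\subseteq[t-1]$. The feasible set is therefore a finite union of rational polytopes. The minimum of $\varepsilon$ is attained at a vertex of one of them. ∎

To compute $\varepsilon_m$, fix $\varepsilon$ and choose each entry in turn as small as possible, stopping at the first zero. That is, let

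$$\ell_t=\big(\min\{1,f_t\}-\varepsilon\big)_+,$$

where $f_t$ is the least positive root of $\sum_{i<t}(f-\ell_i)_+=f$, or $\infty$ if there is none. Lowering an entry only relaxes the later conditions. By induction, this greedy sequence is pointwise at most any schedule, and its entries do not decrease when $\varepsilon$ is lowered.

For $\varepsilon<1$ the first two greedy entries equal $1-\varepsilon>0$, so $\varepsilon_1=\varepsilon_2=1$. The next cases are as follows.

| $m$ | $\varepsilon$ | greedy sequence |
|---|---|---|
| 3 | $2/3$ | $(1,1,0)/3$ |
| 4 | $4/7$ | $(3,3,2,0)/7$ |
| 5 | $12/23$ | $(11,11,10,4,0)/23$ |
| 6 | $9/19$ | $(10,10,10,6,3,0)/19$ |

In each row $f_m=\varepsilon$, so any smaller $\varepsilon$ leaves the $m$-th greedy entry positive. The listed values are therefore exactly $\varepsilon_m$.
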